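\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\B}{\mathbb B}
\newcommand{\CC}{\mathcal C}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\e}{\varepsilon}
\renewcommand{\aa}{\boldsymbol a}
\newcommand{\ah}{a_{\hom}}
\newcommand{\bb}{\mathrm b}
\newcommand{\La}{\Delta_{\aa}}
\newcommand{\expec}[1]{\left\langle #1\right\rangle}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator*{\avg}{avg}

\begin{document}
\title{The Abelian sandpile on the supercritical percolation cluster converges to a ball}
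\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We identify the scaling limit of the single-source Abelian sandpile on the infinite cluster of supercritical Bernoulli bond percolation on $\Z^d$, $d\geq2$. For every percolation parameter strictly between the critical value and one, the rescaled pile converges almost surely to a Euclidean ball filled with a constant, deterministic density. More generally, we show that the sandpile homogenizes to a linear Poisson equation. This is in contrast to the full lattice, where the limiting equation is fully nonlinear and produces fractal patterns. The mechanism is the randomness of the corrector: at large slopes its fluctuations conceal the addition of a harmonic polynomial. We quantify this by a Fourier estimate for the law of the corrector, and use it in an induction over scales.
\medskip

\noindent{\bf Keywords:} Abelian sandpile, percolation, quantitative stochastic homogenization, corrector.
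\end{abstract}

\section{Introduction}
Let $d\geq2$, and declare each nearest-neighbor bond $\bb\in\B^d$ of $\Z^d$ open ($\aa(\bb)=1$) with probability $\lambda$ and closed ($\aa(\bb)=0$) otherwise, independently. For $\lambda>\lambda_c$ the open bonds form a unique infinite cluster $\CC$. Suppose that $0\in\CC$ and put $n$ chips at the origin. A vertex that holds at least as many chips as it has open bonds \textit{topples}: it sends one chip along each of these bonds. After finitely many topplings no vertex can topple. The final configuration $\sigma_n$ and the \textit{odometer} $u_n$, which counts the topplings at each vertex, do not depend on the order of the topplings. They are related by
\begin{equation}\label{eq:odo}
\sigma_n=n\delta_0-\nabla^*(\aa\nabla u_n).
\end{equation}
The problem is to describe $\sigma_n$ for large $n$. The operator in \eqref{eq:odo} is known to homogenize to a multiple of the Laplacian. This does not answer the question, because $u_n$ must take integer values, and that constraint can survive the limit. It does so for $\lambda=1$, where it creates the well-known fractal patterns. We prove that any positive density of closed bonds removes them.

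\paragraph{Theorem (main result).} \textit{Let $d\geq2$ and $\lambda_c<\lambda<1$. There is a constant $\rho=\rho(d,\lambda)>0$ with the following property. Let $D$ be the open Euclidean ball of volume $1/\rho$ centered at the origin. For almost every $\aa$ with $0\in\CC$,
\begin{itemize}
\item $\sigma_n(\lfloor n^{1/d}\,\cdot\,\rfloor)$ converges to $\rho\mathbf 1_D$ weakly-$*$ in $L^\infty(\R^d)$;
\item for every $\e\in(0,1)$ and all large $n$,
\[
\CC\cap(1-\e)n^{1/d}D\ \subset\ \{u_n>0\}\ \subset\ (1+\e)n^{1/d}D.
\]
\end{itemize}}
\noindent We deduce this from a local statement, Theorem~\ref{T1}, which also gives the scaling limit of the identity element of the sandpile group. We obtain neither a rate of convergence nor a closed formula for $\rho$.
\medskip

{\bf Earlier work on sandpiles.} The model goes back to \cite{BTW,Dhar}. On $\Z^d$, Levine and Peres \cite{LP} confined the pile between two balls whose radii differ by a constant factor. Pegden and Smart \cite{PS} proved that it has a scaling limit, which is governed by a fully nonlinear equation. In the plane, Levine, Pegden and Smart \cite{LPS} described that equation through an Apollonian circle packing. Bou-Rabee \cite{BR} proved that a limit exists when the graph is $\Z^d$ and the initial background is random.

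For the diluted lattice, simulations by Sadhu and Dhar \cite{SD} and by Bou-Rabee, Cooperman and Dario \cite{BCD} indicate that the patterns disappear and that the pile becomes round. This prediction motivated the rigidity theorems of \cite{BCD}, among them the absence of non-constant integer-valued harmonic functions of linear growth on $\CC$. To our knowledge, even the existence of a scaling limit on $\CC$ was open. A spherical shape on $\CC$ is known for internal diffusion limited aggregation \cite{Shellef,DLYY}. In that model the final density is prescribed, whereas here it is the main unknown.
\medskip

{\bf The role of the corrector.} For $\xi\in\R^d$ the corrector $\phi_\xi$ is the sublinear function that makes $\ell_\xi(x)=\xi\cdot x+\phi_\xi(x)$ harmonic on $\CC$. Gloria and Otto \cite{GO} obtained moment bounds for the corrector of uniformly elliptic conductances, and Lamacz, Neukamm and Otto \cite{LNO} extended them to a percolation model in which all bonds in one direction are open. For Bernoulli percolation, Armstrong and Dario \cite{AD} developed a large-scale regularity theory and Dario \cite{Dario} proved optimal corrector bounds; see \cite{GQ} for recent work on degenerate conductances. These results say that the corrector is small. We need to know that it is sufficiently random.

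In a pile of radius $R$ the odometer has slope $|\xi|\sim R$. Changing a single bond at distance $t$ therefore changes $\nabla\ell_\xi$ by about $Rt^{-d}$. Each magnitude between $1$ and $R$ is produced by many bonds, and so the law of $\ell_\xi$ should be smooth at all these magnitudes. For linear sums of independent variables this effect is classical \cite{JW}, and it has been used for random Schr\"odinger operators \cite{Chu}. We establish it for the corrector in Proposition~\ref{P:F}. Our starting point is the Green's function formula for the effect of a single bond, which in \cite{GO,LNO} serves to bound fluctuations from above.

It follows that adding a harmonic polynomial to $\ell_\xi$ hardly changes its local law. Hence the sandpile should not feel the trace-free part of the Hessian of the odometer. The remaining difficulty is that the odometer depends on the environment and could select atypical slopes everywhere. We exclude this by an induction over scales, see Proposition~\ref{P:T}.
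\medskip

{\bf Structure of the paper.} Section~\ref{S2} contains the definitions and the known regularity estimates on $\CC$. In Section~\ref{S3} we state Theorem~\ref{T1} and the auxiliary results, and derive Theorem~\ref{T1} and the main result from them. The auxiliary results are proved in Section~\ref{S4}. The appendix explains how the estimates of Section~\ref{S2} follow from the literature. We use the following notation:
\begin{itemize}
\item $\expec\cdot$ is the expectation, and $\lambda\in(\lambda_c,1)$ is fixed;
\item $B_r(x)=x+([-r,r]\cap\Z)^d$, $B_r=B_r(0)$, and $\partial B_r=B_r\setminus B_{r-1}$;
\item a \textit{box} of side $r$ is a set $\square=x+\{0,\ldots,r-1\}^d$; it belongs to the \textit{$r$-grid} if $x\in r\Z^d$, and its \textit{interior} consists of the vertices whose $2d$ lattice neighbors lie in $\square$;
\item $\|v\|_A$ and $\osc_Av$ are the supremum of $|v|$ and the oscillation of $v$ on $\CC\cap A$;
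\item $(f,v)=\sum_xf(x)v(x)$, and $\avg$ denotes an arithmetic mean;
\item constants $c,C$ and those in $\lesssim,\sim$ depend on $d,\lambda$ and on the fixed exponents and degrees in the statement at hand;
\item an event is \textit{overwhelming} in a parameter $P$ if its complement has probability $O(P^{-j})$ for every $j$.
\end{itemize}

\section{General framework}\label{S2}
\subsection{Harmonic functions on the cluster}
For $\bb=\{x,x+e_i\}$ let $\nabla v(\bb)=v(x+e_i)-v(x)$, and let $\nabla^*$ be the adjoint of $\nabla$. We write
\[
\La v(x):=-\nabla^*(\aa\nabla v)(x)=\sum_{y:\ \{x,y\}\text{ open}}(v(y)-v(x)),
\]
and call $v$ \textit{$\aa$-harmonic} in $A$ if $\La v=0$ in $A$. The word ``harmonic'' alone refers to the Laplacian $\Delta$ of $\R^d$. Functions on $\CC$ are extended by zero to $\Z^d$. Caccioppoli's inequality reads
\[
\sum_{B_r}\aa|\nabla v|^2\lesssim\sum_{B_{2r}}\big(r^{-2}v^2+(v\La v)_-\big).
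\]
The next proposition collects our input from the literature \cite{AP,Barlow,AD}. Let $\HH_k$ be the space of $\aa$-harmonic functions on $\CC$ that are $o(|x|^{k+1})$.

\begin{prop}\label{P:reg}
For every $k\in\N_0$ there are $\alpha>0$ and a stationary random field $r_*(x)$ with finite moments of all orders such that the following holds for $r_*(x)\leq r\leq R$ and cubes centered at $x$.
\begin{enumerate}[(i)]
\item $|\CC\cap B_r|\gtrsim r^d$, and any two vertices of $\CC\cap B_r$ are joined by an open path of length $\lesssim r$.
\item If $v$ vanishes outside $B_r$, then $\|v\|_{B_r}\lesssim r^2\|\La v\|_{B_r}$.
\item If $v$ is $\aa$-harmonic in $B_{2r}$, then $(\osc_{B_r}v)^2\lesssim r^{2-d}\sum_{B_{2r}}\aa|\nabla v|^2$. If also $v\geq0$, then $\|v\|_{B_r}\lesssim\min_{\CC\cap B_r}v$.
\item If $v\geq0$ and $\La v\geq0$ in $B_{2r}$, then $\|v\|_{B_r}\leq\e\|v\|_{B_{2r}}+C(\e)r^{-d}\sum_{B_{2r}}v$ for every $\e>0$.
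\item The dimension of $\HH_k$ is bounded in terms of $d$ and $k$. For each $\psi\in\HH_k$ there is a harmonic polynomial $q$ of degree at most $k$, and for each such $q$ there is $\psi\in\HH_k$, with $\|\psi-q\|_{B_r}\lesssim r^{-\alpha}\|q\|_{B_r}$ for all $r\geq r_*(x)$. In particular, $\|\psi\|_{B_R}\lesssim(R/r)^k\|\psi\|_{B_r}$.
\item If $v$ is $\aa$-harmonic in $B_R$, there is $\psi\in\HH_k$ with $\|v-\psi\|_{B_r}\lesssim(r/R)^{k+1}\osc_{B_R}v$ for all $r\in[r_*(x),R]$.
\end{enumerate}
\end{prop}
Each argument below uses finitely many $k$, and $r_*$ then denotes the largest of the corresponding radii. By (v) and (vi) there is an $\aa$-harmonic function $\ell_\xi$ on $\CC$, unique up to a constant, such that $\phi_\xi=\ell_\xi-\xi\cdot x$ is sublinear. Its increments are stationary and linear in $\xi$, and
\begin{equation}\label{eq:sub}
\osc_{B_r(x)}\phi_\xi\lesssim|\xi|r^{1-\alpha_1}\qquad(r\geq r_*(x)),
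\end{equation}
where $\alpha_1\leq\frac14$ is an admissible exponent for $k=1$. The effective conductivity $\ah>0$ is the scalar defined by $\ah\,\xi\cdot\xi'=\sum_i\expec{(\aa\nabla\ell_\xi\nabla\ell_{\xi'})(\{0,e_i\})}$. The next two lemmas are standard consequences of Proposition~\ref{P:reg}.

\begin{lemma}\label{L:reg}
After enlarging $r_*$, the following holds for $R\geq r_*(x)$ and cubes centered at $x$. For every function $v$ there is a slope $\xi$ such that, for all $r\in[r_*(x),R]$,
\begin{equation}\label{eq:C1}
R|\xi|+\tfrac Rr\osc_{B_r}v+\big(\tfrac Rr\big)^{3/2}\osc_{B_r}(v-\ell_\xi)\lesssim\osc_{B_R}v+R^2\|\La v\|_{B_R}.
\end{equation}
Moreover, $\big||B_R|^{-1}\sum_{B_R}\aa\nabla\ell_\xi\nabla\ell_{\xi'}-\ah\,\xi\cdot\xi'\big|\lesssim R^{-c}|\xi||\xi'|$ for all $\xi,\xi'$.
\end{lemma}

We call $\aa$ \textit{$t$-regular} if $r_*\leq\sqrt t$ on $B_{t^2}$. This event is overwhelming in $t$, and almost surely it holds for all large $t$. For an open set $O\subset\R^d$, we say that $v_n$ \textit{converges to $\bar v$ at scale $t_n$ in $O$} if $t_n^{-2}v_n(x)-\bar v(x/t_n)\to0$ uniformly in $x\in\CC\cap t_nQ$, for every compact $Q\subset O$.

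\begin{lemma}\label{L:comp}
Let $t_n\to\infty$ and let $\aa_n$ be $t_n$-regular. Suppose that $t_n^{-2}v_n$ and $\Delta_{\aa_n}v_n$ are bounded on $t_nQ$, uniformly in $n$, for every compact $Q\subset O$. Then a subsequence converges at scale $t_n$ to some $\bar v\in C^1(O)$. Along it:
\begin{enumerate}[(a)]
\item if $x_n/t_n\to x\in O$, $\e>0$ is small, and $\xi_n$ is the slope in \eqref{eq:C1} for $v_n$ on $B_{\e t_n}(x_n)$, then $\xi_n/t_n\to\nabla\bar v(x)$;
\item if $w_n$ is a second such sequence, the measures $t_n^{-d-2}\sum_\bb(\aa_n\nabla v_n\nabla w_n)(\bb)\,\delta_{\bb/t_n}$ converge vaguely in $O$ to $\ah\nabla\bar v\cdot\nabla\bar w\,dx$;
\item $(\Delta_{\aa_n}v_n)(\lfloor t_n\,\cdot\,\rfloor)$ converges to $\ah\Delta\bar v$, locally weakly-$*$.
\end{enumerate}
\end{lemma}

\subsection{Recurrent functions}
Let $\deg(x)$ be the number of open bonds at $x$, and $\deg_F(x)$ the number of those that lead into $F$. The following is Dhar's notion of recurrence \cite{Dhar}, stated for odometers.

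\begin{definition}\label{D:rec}
An integer-valued function $u$ is \textit{recurrent} in $V$ if $\La u<\deg$ on $\CC\cap V$, and every finite non-empty $F\subset\CC\cap V$ contains a vertex $x$ with $\La u(x)\geq\deg_F(x)$. For a box $\square$, let $\mathcal R(\square)$ be the set of $u:\CC\cap\square\to\Z$ that are recurrent in the interior of $\square$.
\end{definition}
Sets $F$ with one or two points show that $0\leq\La u\leq2d$ in $V$, and that $\La u\geq1$ at one end of each open bond of $\CC\cap V$.

The odometer $u_n$ is recurrent in $\{u_n>0\}\setminus\{0\}$. Indeed, given $F\subset\{u_n>0\}$, let $x\in F$ be the vertex whose last toppling comes first. It later receives a chip from each of its neighbors in $F$, so $\sigma_n(x)\geq\deg_F(x)$.

\begin{lemma}[comparison]\label{L:max}
If $u,u'\in\mathcal R(\square)$, the maximum of $u-u'$ on $\CC\cap\square$ is attained outside the interior of $\square$.
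\end{lemma}
\begin{proof}
Otherwise the set $F$ of maximizers lies in the interior. As $u-u'$ is integer-valued, $\La u\leq\La u'-(\deg-\deg_F)<\deg_F$ on $F$. This contradicts the recurrence of $u$.
\end{proof}

\section{Main result}\label{S3}

\begin{theo}[Homogenization of recurrent functions]\label{T1}
Let $d\geq2$ and $\lambda_c<\lambda<1$. There is a constant $\rho=\rho(d,\lambda)$ such that the following holds almost surely. Let $O\subset\R^d$ be open, let $R_n\to\infty$, and let $u_n$ be recurrent in $R_nO$. If $u_n$ converges to $\bar u\in C(O)$ at scale $R_n$, then
\[
\ah\Delta\bar u=\rho\qquad\text{in }O.
\]
\end{theo}
The functions $u_n$ may depend on $\aa$ in any way. The theorem fails for $\lambda=1$: on $\Z^d$ the function $\frac j2x_1(x_1+1)$ is recurrent for each integer $j\in[d,2d-1]$.

For a finite set $V\subset\CC$, the identity of the sandpile group of $V$ (with sink $\CC\setminus V$) is $\La u|_V$, where $u$ is the function that is recurrent in $V$ and vanishes outside $V$. Proposition~\ref{P:reg}(ii), Lemma~\ref{L:comp} and Theorem~\ref{T1} therefore give:
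\begin{corollary}
Almost surely, for every bounded open $O$, the identity of the sandpile group of $\CC\cap RO$, rescaled by $R$, converges weakly-$*$ in $L^\infty(O)$ to the constant $\rho$ as $R\to\infty$.
\end{corollary}

\subsection{Outline and Proof of Theorem~\ref{T1}}
The starting point is an estimate on the characteristic function of the corrector. Let $\FF_s$ be the $\sigma$-algebra generated by the bonds in $B_s$. For $f$ supported in $B_s$ we measure how visible $f$ is from distance $s$ by
\[
\mu_f(s):=\max\big\{(f,v)\ :\ v:B_s\to[-1,1],\ \La v=0\text{ in }B_{s-1}\big\}.
\]
This quantity is $\FF_s$-measurable and non-increasing in $s$.

\begin{prop}[Fourier decay]\label{P:F}
Let $\kappa>0$, $P=|\xi|\geq2$, and let $r,s$ be integers with $P^\kappa\leq r$ and $rP^\kappa\leq s\leq P$. Let $f$ and $\Psi$ be $\FF_s$-measurable, with $|\Psi|\leq1$. Suppose that on $\{\Psi\neq0\}$ the function $f$ is supported on vertices of $B_r$ that are connected to $\partial B_s$, and
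\[
\textstyle\sum f=0,\qquad\sum|f|\leq P^3,\qquad P\mu_f(s)\geq s^d.
\]
Then $\big|\expec{\Psi e^{i(f,\ell_\xi)}}\big|\lesssim P^{-j}$ for every $j\in\N$.
\end{prop}
This is the only place where $\lambda<1$ is used. The proposition has two consequences. The first allows us to compare different large slopes.

\begin{lemma}\label{L:equi}
Let $f$ be deterministic and finitely supported with $\sum f=0$, and let $E$ be an event on which the support of $f$ lies in $\CC$. Then $\expec{\mathbf 1_Ee^{i(f,\ell_\xi)}}$ converges as $|\xi|\to\infty$.
\end{lemma}

The second consequence is an approximate invariance of the law of $\ell_\xi$.
\begin{definition}
An \textit{observable} on a finite set $A\subset\Z^d$ is a measurable quantity $Y(h)$ that depends only on the bonds in $A$, on the set $\CC\cap A$, and on a function $h:\CC\cap A\to\R$. It has \textit{resolution} $\eta$ if $|Y(h)-Y(h')|\leq\eta^{-1}\osc_A(h-h')$ for all $h,h'$.
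\end{definition}

\begin{lemma}\label{L:shift}
For $\kappa\in(0,1)$ and $N\in\N$ there is $\gamma>0$ such that the following holds. Let $\eta,\Lambda\geq1$ and $r\in\N$ satisfy $\Lambda\eta r^d\leq|\xi|^{1-\kappa}$. Let $Y$ be an observable on $B_r$ with resolution $\eta$ and $|Y|\leq1$. Let $q$ be a harmonic polynomial of degree at most $N$ with $|q|\leq\Lambda\eta$ on $[-r,r]^d$. Then
\[
\big|\expec{Y(\ell_\xi+q)}-\expec{Y(\ell_\xi)}\big|\lesssim\Lambda r^{-\gamma}.
\]
\end{lemma}

After averaging over several boxes, the polynomial may even depend on $\aa$. A \textit{row} is a family of $M$ boxes $\square_j=\square+jMre_1$, $j=1,\ldots,M$, of side $r$. We denote their centers by $x_j$.

\begin{lemma}\label{L:unif}
For $\kappa\in(0,1)$ and $A\in\N$ there is $C_1$ such that the following holds. Let $M\geq2$, $r\geq M^{C_1}$, $\eta\geq1$ and $\eta r^{d+1}\leq|\xi|^{1-\kappa}$. Consider a row in a cube $W\subset\R^d$ of side $M^2r$, and observables $Y_j$ on $\square_j$ with resolution $\eta$ and values in $[0,1]$. Let $\mathcal P$ be the set of polynomials $q$ of degree at most $A$ with constant Laplacian and $|q|\leq M^A\eta$ on $W$. Set $q_j=q-\frac{\Delta q}{2d}|x-x_j|^2$. Then
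\[
\Big\langle\sup_{q\in\mathcal P}\Big|\avg_j\big(Y_j(\ell_\xi+q_j)-Y_j(\ell_\xi)\big)\Big|\Big\rangle\lesssim M^{-1/4}.
\]
\end{lemma}

Iterating this lemma connects a fixed scale $r_0$ to the macroscopic one. A \textit{score} is a translation covariant rule that assigns a number $S(\square,u)\in[0,1]$ to each box $\square$ of side $r_0$ and each $u\in\mathcal R(\square)$, using only $u$, the set $\CC\cap\square$ and the bonds in $\square$. With the convention $\sup\emptyset=0$, the best score near a function $h$ is
\begin{equation}\label{eq:Y0}
Y_0(h):=\sup\big\{S(\square,u)\ :\ u\in\mathcal R(\square),\ \osc_\square(u-h)\leq M^7r_0^2\big\}.
\end{equation}

\begin{prop}\label{P:T}
There is $C_2$ such that for all integers $M\geq C_2$, $r_0\geq M^{C_2}$ and every score $S$, the following holds almost surely. For every sequence $u_n$ as in Theorem~\ref{T1}, and every closed cube $Q\subset O$ on which $\nabla\bar u$ does not vanish,
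\[
\limsup_{n\to\infty}\ \avg_{\square\subset R_nQ}S(\square,u_n)\leq\limsup_{|\xi|\to\infty}\expec{Y_0(\ell_\xi)}+C_2M^{-1/4}.
\]
The average is over boxes of the $r_0$-grid.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{T1}]
We define an observable $T$ that predicts the density of chips, and show that the prediction is correct on average.

\step1 The observable $T$.

Let $\square$ be a box of side $r$ with center $x_\square$. For $u\in\mathcal R(\square)$ and $\tau\in[0,2d]$ set
\[
e(u,\tau,h):=r^{-2}\osc_\square\Big(u-h-\frac{\tau|x-x_\square|^2}{2d\,\ah}\Big).
\]
Suppose that $r$ is large and that $\CC$ has a vertex within Euclidean distance $r/4$ of $x_\square$. Vertices outside the interior of $\square$ have distance at least $(r-1)/2$ from $x_\square$. Hence Lemma~\ref{L:max} gives a constant $C_3$ with
\[
\tau'-\tau\leq C_3\big(e(u,\tau,h)+e(u',\tau',h)\big)
\]
for any two pairs $(u,\tau)$ and $(u',\tau')$. For every $\aa$, define $T(h):=\sup_{u,\tau}(\tau-C_3e(u,\tau,h))_+$. Then $T/(2d)$ is an observable with values in $[0,1]$ and resolution $\eta\sim r^2$. Under the above condition on $\CC$,
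\begin{equation}\label{eq:T}
|T(h)-\tau|\leq C_3e(u,\tau,h)\qquad\text{for all }u,\tau.
\end{equation}

We claim that $\bar T(r):=\lim_{|\xi|\to\infty}\expec{T(\ell_\xi)}$ exists. Fix one of the finitely many possibilities for $\CC\cap\square$ and the bonds in $\square$. The functions on $\CC\cap\square$ that are $\aa$-harmonic in the interior form a space defined by integer equations. Its quotient by the constants and by its integer-valued elements is a compact torus. Adding an integer-valued element permutes $\mathcal R(\square)$, so $T$ is a continuous function on this torus. It is thus a uniform limit of linear combinations of $e^{2\pi i(f,h)}$ with $f$ integer-valued and $\sum f=0$. The claim follows from Lemma~\ref{L:equi}.

\step2 Flat boxes.

Let $M$ be a large power of two. Let $J$ and $r\geq J$ be powers of two, and $r_0=M^3r$. For a box $\square$ of side $r_0$ and $u\in\mathcal R(\square)$, let $\sigma=\La u$ at interior vertices in $\CC$ and $\sigma=0$ elsewhere in $\square$. Write $\sigma_A=\avg_A\sigma$. Divide $\square$ into $J^d$ equal boxes $\square'$, and call $u$ \textit{flat} if $\avg_{\square'}|\sigma_{\square'}-\sigma_\square|\leq1/J$. Consider the scores
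\[
S^+=\frac{\sigma_\square}{2d}\,\mathbf 1_{\rm flat},\qquad S^-=\Big(1-\frac{\sigma_\square}{2d}\Big)\mathbf 1_{\rm flat},
\]
and the corresponding quantities $Y_0^\pm$ from \eqref{eq:Y0}. We claim that, for some $J=J(M)$ and all large $r$,
\begin{equation}\label{eq:base}
\limsup_{|\xi|\to\infty}\expec{Y_0^+(\ell_\xi)}\leq\frac{\bar T(r)}{2d}+CM^{-1/4},\qquad
\limsup_{|\xi|\to\infty}\expec{Y_0^-(\ell_\xi)}\leq1-\frac{\bar T(r)}{2d}+CM^{-1/4}.
\end{equation}

Assume $0\in\square$, and let $W$ be the concentric cube of side $M^2r$. Let $\aa$ be $r_0$-regular, and let $u$ be flat with $\osc_\square(u-\ell_\xi)\leq M^7r_0^2$. If $J$ is suitably chosen and $r$ is large, there is a polynomial $q$ of degree at most $15$, with $\tau:=\ah\Delta q\in[0,2d]$ constant, such that
\begin{equation}\label{eq:flat}
\sup_W|q|\leq M^{14}r^2,\qquad\osc_W(u-\ell_\xi-q)\leq r^2/M,\qquad|\tau-\sigma_\square|\leq1/M.
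\end{equation}
Otherwise there are counterexamples with $J,r\to\infty$ and $M$ fixed. By Lemma~\ref{L:comp}, after subtracting constants, a subsequence of $u-\ell_\xi$ converges at scale $r_0$ to a function on the open unit cube that is bounded by $M^7$. By flatness, its Laplacian is the constant $\lim\sigma_\square/\ah$. Its Taylor polynomial of degree $15$ at the center has error $\lesssim M^{7-16}$ on the concentric cube of side $1/M$. Since $r_0^2=M^6r^2$, this polynomial, rescaled, eventually satisfies \eqref{eq:flat}, a contradiction.

Fix a row in $W$, and let $T_j$ be the observable $T$ on $\square_j$. By \eqref{eq:T} and \eqref{eq:flat}, we have $|T_j(\ell_\xi+q_j)-\sigma_\square|\lesssim1/M$ for all $j$. With $\mathcal P$ as in Lemma~\ref{L:unif} for $A=15$, it follows that
\[
\big|\sigma_\square-\avg_jT_j(\ell_\xi)\big|\leq\frac CM+\sup_{q\in\mathcal P}\Big|\avg_j\big(T_j(\ell_\xi+q_j)-T_j(\ell_\xi)\big)\Big|.
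\]
The right-hand side does not depend on $u$. Lemma~\ref{L:unif}, stationarity and Step~1 now give \eqref{eq:base}.

\step3 Conclusion.

Let $I=16d^2J^2M$. Consider the scales $L_i=J^iL_0$, $i=0,\ldots,I$, where the power of two $L_0$ is so large that \eqref{eq:base} and Proposition~\ref{P:T} apply with each $r_0=L_i$. We work on the event that Proposition~\ref{P:T} holds for the resulting countably many scores, as $M$ ranges over the large powers of two.

Let $u_n$ and $Q$ be as in that proposition. On the union of the boxes of the $L_I$-grid in $R_nQ$, let $\sigma^i$ be obtained by averaging $\La u_n$ over each box of the $L_i$-grid. The differences $\sigma^{i-1}-\sigma^i$ are orthogonal, so $\sum_i\avg|\sigma^{i-1}-\sigma^i|^2\leq4d^2$. If $L_0$ is large, then $\avg|\sigma^{i-1}-\sigma^i|\geq1/(2J)$ on every box of the $L_i$-grid on which $u_n$ is not flat. Hence the proportion of such boxes, averaged over $i=1,\ldots,I$, is at most $1/M$.

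We apply Proposition~\ref{P:T} to $S^+$ and $S^-$ at each scale, insert \eqref{eq:base} and average over $i$. By Lemma~\ref{L:comp}(c) this gives
\[
\Big|\frac1{|Q|}\int_Q\ah\Delta\bar u-\rho_M\Big|\lesssim M^{-1/4},\qquad\rho_M:=\avg_{1\leq i\leq I}\bar T(M^{-3}L_i).
\]
The numbers $\rho_M\in[0,2d]$ are deterministic. Let $\rho$ be one of their limit points. Since $Q$ is arbitrary, $\ah\Delta\bar u=\rho$ almost everywhere on $\{\nabla\bar u\neq0\}$.

It remains to show that $\{\nabla\bar u=0\}$ is a null set. Since $\bar u\in W^{2,2}_{\rm loc}$, we have $\Delta\bar u=0$ almost everywhere on that set. But $\La u_n\geq1$ at one end of every open bond of $\CC\cap R_nO$. So Proposition~\ref{P:reg}(i) gives $\Delta\bar u\geq c>0$ almost everywhere in $O$.
\end{proof}

\subsection{Proof of the main result}
Let $R=n^{1/d}$ and $V_n=\{u_n>0\}$. Almost surely, $r_*\leq R^{1/4}$ on $B_{R^{d+1}}$ for all large $n$. The set $V_n$ is connected, and each open bond in it has a chip at one of its ends. Hence, for large $n$,
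\begin{equation}\label{eq:vol}
|V_n\cap B_r(x)|\lesssim\sum_{B_{r+1}(x)}\sigma_n.
\end{equation}
In particular $|V_n|\lesssim n$ and $V_n\subset B_{Cn}$.

\step1 Non-degeneracy.

We claim that there is $\e_0>0$ such that, for fixed $\theta>0$, large $n$ and $x\in\CC\cap B_{Cn}$,
\begin{equation}\label{eq:nondeg}
0\notin B_{\theta R}(x)\quad\text{and}\quad\|u_n\|_{B_{\theta R}(x)}\leq\e_0(\theta R)^2\qquad\text{imply}\qquad u_n(x)=0.
\end{equation}
Put $m(r)=\|u_n\|_{B_r(x)}$ for $\sqrt R\leq r\leq\theta R$. In $B_r(x)$ we have $u_n\geq0$ and $\La u_n=\sigma_n\geq0$. Testing with a cut-off and using Caccioppoli's inequality gives $\sum_{B_{r/3}(x)}\sigma_n\lesssim r^{d-2}m(r)$. By \eqref{eq:vol} and Proposition~\ref{P:reg}(iv),
\[
m(r/8)\leq\big(\e+C(\e)r^{-2}m(r)\big)m(r).
\]
For suitable $\e$ and $\e_0$, the bound $m(r)\leq\e_0r^2$ therefore implies $m(r/8)\leq8^{-6}m(r)$. Iterating down to $r\sim\sqrt R$ gives $u_n(x)\leq C(\theta)R^{-1}<1$, which proves \eqref{eq:nondeg}.

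\step2 A priori bounds.

If $0\notin B_{2r}(x)$ and $r\geq r_*(x)$, then Proposition~\ref{P:reg}(ii) and (iii) give
\begin{equation}\label{eq:harn}
\|u_n\|_{B_r(x)}\lesssim\min_{\CC\cap B_r(x)}u_n+r^2.
\end{equation}
When $r$ is a large multiple of $R$, the minimum vanishes because $|V_n|\lesssim n$. Thus $u_n\lesssim R^2$ outside $B_{CR}$. Now \eqref{eq:nondeg} with large $\theta$ shows that $V_n\subset B_{C'R}$. Applying \eqref{eq:harn} along chains of cubes gives $u_n\leq C(\theta)R^2$ outside $B_{\theta R}$, for every $\theta>0$.

\step3 Identification of the limit.

By Lemma~\ref{L:comp}, every subsequence has a further subsequence along which $u_n$ converges at scale $R$ in $\R^d\setminus\{0\}$ to some $\bar u\geq0$, and $\sigma_n(\lfloor R\,\cdot\,\rfloor)$ converges weakly-$*$ to some $\bar\sigma$. Both limits have bounded support, $\int\bar\sigma=1$, and $\ah\Delta\bar u=\bar\sigma$ away from $0$. By B\^ocher's theorem, $\ah\Delta\bar u=\bar\sigma-c\delta_0$ in $\R^d$, and integration gives $c=1$.

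Theorem~\ref{T1} applies on relatively compact open subsets of $\{\bar u>0\}\setminus\{0\}$, and gives $\bar\sigma=\rho$ there. Almost everywhere on $\{\bar u=0\}$ we have $\bar\sigma=0$. Hence $\rho>0$ and
\[
\ah\Delta\bar u=\rho\mathbf 1_{\{\bar u>0\}}-\delta_0.
\]
This equation has a radial solution $u_*$, which is positive in $D$ and zero outside $D$. The difference $w=\bar u-u_*$ has bounded Laplacian and bounded support, and $w\Delta w\geq0$. So $w=0$. This proves the first assertion of the main result.

The outer inclusion follows from $\bar u=u_*$ and \eqref{eq:nondeg}. The inner inclusion outside $B_{\theta R}$ follows from the positivity of $u_*$. Since $\La u_n\leq2d$ everywhere, the minimum principle and Proposition~\ref{P:reg}(ii) extend it to $B_{\theta R}$ when $\theta$ is small. \qed

\section{Proofs of the auxiliary results}\label{S4}
\subsection{Proof of Proposition~\ref{P:F} -- Fourier decay}
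We look for a scale at which single bonds have a small but not negligible effect on $(f,\ell_\xi)$, and then resample a sparse set of bonds at that scale. We may assume that $P$ is large. Let $\delta=1/200$ and $\mu=\mu_f$. The following event $\mathcal G$ is overwhelming in $P$:
\begin{itemize}
\item no finite cluster joins $B_r$ to $\partial B_s$;
\item $r_*\leq r^{\delta/2}$ on $B_{P^{11}}$, both for $\aa$ and for each configuration obtained by closing one bond of $B_{P^{11}}$.
\end{itemize}
For the first item see \cite[Chapter~8]{Grimmett}. In Steps~1 and~2 we work on $\mathcal G\cap\{\Psi\neq0\}$, where $f$ is supported in $\CC$.

\step1 Choice of the scale.

Let $t$ be the first of the radii $2s,4s,\ldots$ with $P\mu(t)\leq t^{d-1-4\delta}$. It is a stopping time for the $\sigma$-algebras $\FF_{2^js}$. Since $\mu\leq P^3$, we have $t\lesssim P^5$. By minimality, or by hypothesis if $t=2s$, we have $P\mu(t/2)\geq(t/2)^{d-1-4\delta}\geq1$.

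Let $v$ be a maximizer for $\mu(t/2)$, and choose $k$ with $\kappa(k+1)\geq5$. Proposition~\ref{P:reg}(v) and (vi) give $\psi\in\HH_k$ with $\|v-\psi\|_{B_r}\lesssim P^{-5}$ and $\|\psi\|_{B_{8t}}\lesssim1$. Thus $\mu(8t)\gtrsim(f,\psi)\geq\mu(t/2)-CP^{-2}$, and so
\begin{equation}\label{eq:mu}
P\mu(t)\sim P\mu(8t)\sim t^{d-1-4\delta}.
\end{equation}

\step2 Many bonds have the right influence.

Let $g$ be the function of finite energy on $\CC$, unique up to a constant, such that $\sum\aa\nabla g\nabla w=(f,w)$ for all $w$ of finite energy. Let $A_t=B_{6t}\setminus B_{3t}$ and $G=t^dg/\mu(t)$. We claim that
\begin{equation}\label{eq:G}
\sum_{\bb\not\subset B_{2t+1}}\aa|\nabla G|^2\lesssim t^{d+2},\qquad\osc_{A_t}G\gtrsim t^2.
\end{equation}
For the first bound, let $\mathcal E=\sum_{\bb\not\subset B_{2t+1}}\aa|\nabla g|^2$. Let $\nabla w$ be the orthogonal projection of $\mathbf 1_{\bb\not\subset B_{2t+1}}\nabla g$ onto the gradients of finite energy. Then $w$ is $\aa$-harmonic in $B_{2t}$ and has energy at most $\mathcal E$. By Proposition~\ref{P:reg}(iii),
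\[
\mathcal E=(f,w)\leq\mu(t)\osc_{B_t}w\lesssim\mu(t)t^{1-d/2}\mathcal E^{1/2}.
\]
For the second bound, let $v$ be a maximizer for $\mu(8t)$, and let $\chi$ be a cut-off for $B_{4t}$ in $B_{5t}$. Normalize $g$ to vanish at a vertex of $\CC\cap A_t$. Writing $[\,\cdot\,]$ for the mean over the two ends of a bond, we have
\[
\mu(8t)=\sum\aa\nabla g\nabla(\chi v)-\sum\aa\nabla v\nabla(\chi g)=\sum\aa\nabla\chi\,\big([v]\nabla g-[g]\nabla v\big).
\]
By Caccioppoli's inequality the right-hand side is $\lesssim t^{d-2}\osc_{A_t}g$. With \eqref{eq:mu}, this proves \eqref{eq:G}.

Next, with $e=\xi/P$, we claim that
\begin{equation}\label{eq:corr}
\sum_{A_t}\aa|\nabla G\,\nabla\ell_e|\gtrsim t^{d+1}.
\end{equation}
If not, there is a sequence of counterexamples with $t\to\infty$ and $e\to\bar e$ along which the sum is $o(t^{d+1})$. By \eqref{eq:G} and Proposition~\ref{P:reg}(iii), Lemma~\ref{L:comp} applies to $G$ and $t\ell_e$ in the connected set $O=\{|x|_\infty>2\}$. The limit $\bar G$ is harmonic and non-constant, and $\nabla\bar G\in L^2(O)$. By Lemma~\ref{L:comp}(b), $\bar e\cdot\nabla\bar G$ vanishes for $3<|x|_\infty<6$, and hence in $O$ by analyticity. So $\nabla\bar G$ is constant on each line parallel to $\bar e$ that is contained in $O$. Being square integrable, it vanishes on these lines. By analyticity $\bar G$ is constant, a contradiction.

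By \eqref{eq:C1}, we have $|\nabla G|\lesssim t^{1+\delta/2}$ and $|\nabla\ell_e|\lesssim t^{\delta/2}$ on all bonds of $A_t$, open or closed, with both ends in $\CC$. By \eqref{eq:mu}, $P\mu(t)t^{-d}\sim t^{-1-4\delta}$. For any two such bonds, therefore,
\begin{equation}\label{eq:up}
|\nabla g(\bb)\nabla\ell_\xi(\bb')|\lesssim t^{-3\delta}.
\end{equation}
Call a bond of $A_t$ \textit{active} if it is an open bond of $\CC$ and $|\nabla g\nabla\ell_\xi|\geq ct^{-4\delta}$ on it. For small $c$, \eqref{eq:corr} and \eqref{eq:up} show that there are $\gtrsim t^{d-\delta}$ active bonds.

An active bond carries a non-zero current $\nabla\ell_\xi$, so closing it does not cut off a finite part of $\CC$. By Proposition~\ref{P:reg}(i) and the definition of $\mathcal G$, it has a \textit{bypass}: an open path of length at most $t^\delta$ that joins its ends and does not use it.

\step3 Test bonds.

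Using additional randomness, sample $K=\lceil t^{12\delta}\rceil$ independent uniform bonds of $A_t$. Discard each one that lies within distance $\sqrt t$ of an earlier one. The \textit{test bonds} are the remaining ones that have a bypass and whose ends lie in $\CC$.

Changing the states of test bonds does not change $f$, $\Psi$, $t$, the vertex set of $\CC$, or the set of test bonds. We condition on the sample, on the set of test bonds and on the states of all other bonds. The states of the test bonds are then independent with parameter $\lambda$.

The probability that $j$ or more samples are discarded is at most $(CK^2t^{-d/2})^j$. By Step~2 and Chernoff's bound, the following thus holds on the intersection of $\{\Psi\neq0\}$ with an overwhelming event: $\mathcal G$ occurs, and $\gtrsim t^{11\delta}$ test bonds are active. Fix such an outcome $\aa$. It suffices to bound the conditional expectation of $e^{i(f,\ell_\xi)}$ at this outcome. Below, $g$ and $\ell_\xi$ refer to $\aa$.

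\step4 Resampling.

For a test bond $\bb$, define $g_\bb$ by $\sum\aa\nabla g_\bb\nabla w=\nabla w(\bb)$ for all $w$ of finite energy. By truncation, $g_\bb$ is bounded. Put $H(\bb,\bb')=\nabla g_{\bb'}(\bb)$. The number $H(\bb,\bb)$ is the energy of $g_\bb$, and also the effective resistance across $\bb$. So $H(\bb,\bb)\leq t^\delta$, and $H(\bb,\bb)\leq t^\delta/(1+t^\delta)$ if $\bb$ is open. For $\bb\neq\bb'$, Proposition~\ref{P:reg}(iii) and \eqref{eq:C1}, on a cube of radius $c\sqrt t$ around $\bb$, give $|H(\bb,\bb')|\lesssim t^{\delta-d/4}$.

Let $\mathsf M$ be the matrix obtained from $H$ by adding $1-2\aa(\bb)$ to the diagonal entries. Then
\begin{equation}\label{eq:M}
|\mathsf M(\bb,\bb)|\gtrsim t^{-\delta},\qquad|\mathsf M(\bb,\bb')|\lesssim t^{\delta-1/2}\quad(\bb\neq\bb'),
\end{equation}
and $|\mathsf M(\bb,\bb)|\leq1$ if $\bb$ is open.

Flip the test bonds in a set $E$, and let $\e_\bb=\mathbf 1_E(\bb)$. The restriction $\mathsf M_E$ of $\mathsf M$ to $E\times E$ is invertible by \eqref{eq:M}. The function
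\[
\ell_\xi^E:=\ell_\xi-\sum_{\bb\in E}\big(\mathsf M_E^{-1}\nabla\ell_\xi|_E\big)(\bb)\,g_\bb
\]
is harmonic for the flipped configuration, as one checks from $-\La g_\bb=\nabla^*\delta_\bb$. It differs from $\ell_\xi$ by a bounded function, so it is the function $\ell_\xi$ of that configuration. Since $(f,g_\bb)=\nabla g(\bb)$,
\[
(f,\ell^E_\xi)=(f,\ell_\xi)-\nabla g|_E\cdot\mathsf M_E^{-1}\nabla\ell_\xi|_E
=(f,\ell_\xi)-\sum_\bb\theta_\bb\e_\bb+\sum_{j\geq1}\Phi_j(\e).
\]
Here $\theta_\bb=\nabla g(\bb)\nabla\ell_\xi(\bb)/\mathsf M(\bb,\bb)$, and $\Phi_j$ comes from the $j$th term in the Neumann series of $\mathsf M_E^{-1}$ around its diagonal. It is a polynomial of degree at most $j+1$ in $\e$. By \eqref{eq:up} and \eqref{eq:M},
\[
|\theta_\bb|\leq1,\qquad\sum_\bb\theta_\bb^2\gtrsim t^{3\delta},\qquad|\Phi_j|\lesssim t^{10\delta}\big(Ct^{14\delta-1/2}\big)^j\leq t^{-j/4}.
\]
Fix $l\in\N$. Truncating the series and the exponential at order $l$ gives $\exp(i\sum_j\Phi_j)=\Pi(\e)+O(t^{-l/4})$, where $\Pi$ is a multilinear polynomial of degree at most $l(l+1)$. As $|\Pi|\leq2$ on the discrete cube, its coefficients are bounded in terms of $l$.

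Under the conditional law, the $\e_\bb$ are independent Bernoulli variables with parameter $\lambda$ or $1-\lambda$. Since $0<\lambda<1$, the mean of $e^{-i\theta_\bb\e_\bb}$ has modulus at most $e^{-c\theta_\bb^2}$. For each monomial of $\Pi$ we integrate out the variables that do not occur in it. The conditional expectation is therefore bounded by
\[
C(l)\big(K^{l(l+1)}\exp(-ct^{3\delta})+t^{-l/4}\big).
\]
Since $t\geq P^\kappa$ and $l$ is arbitrary, the proposition follows. \qed

\subsection{Proofs of Lemma~\ref{L:equi} and Lemma~\ref{L:shift}}
\begin{proof}[Proof of Lemma~\ref{L:equi}]
Let $E'\subset E$ be the event that the linear form $\xi\mapsto(f,\ell_\xi)$ is not zero. It suffices to show that $\expec{\mathbf 1_{E'}e^{i(f,\ell_\xi)}}\to0$. Let $P=|\xi|$, $\kappa=1/(4d+4)$, $r=\lceil P^\kappa\rceil$ and $s=r^2$. Let $\Gamma\in\FF_s$ be the event that $f$ satisfies the hypotheses of Proposition~\ref{P:F}.

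On $E'$, testing with the functions $\ell_{e_i}$ shows that $\liminf_{s\to\infty}s\mu_f(s)>0$. Since $s^{d+1}\sim P^{1/2}$, the event $\Gamma$ holds on $E'$ for all large $P$. By martingale convergence, $\Psi=\mathbf 1_\Gamma\expec{\mathbf 1_{E'}\,|\,\FF_s}$ tends to $\mathbf 1_{E'}$ in $L^1$. Now apply Proposition~\ref{P:F}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:shift}]
We may assume that $r$, and hence $P=|\xi|\geq r^d$, is large. Let $\kappa'=\kappa/(8N+8d)$, $r'=\lceil rP^{\kappa'}\rceil$ and $s=\lceil r'P^{\kappa'}\rceil\leq P$.

\step1 Reduction to bounded dimension.

Let $U$ be the set of vertices of $B_r$ that are connected to $\partial B_s$. We identify functions on $U$ modulo constants with functions of sum zero, and use the Euclidean norm. Let $\Gamma\in\FF_s$ be the event that there exist
\begin{itemize}
\item a function $\psi$ on $B_s$, $\aa$-harmonic in $B_{s-1}$, with $|\psi|\leq C\Lambda\eta P^{2\kappa'N}$ on $B_s$ and $|\psi-q|\leq C\Lambda\eta r^{-\alpha}$ on $U$;
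\item a space $E$ of functions on $U$ of sum zero, of dimension at most $C$ and containing $\psi|_U$, such that $v|_U$ is within distance $1/P$ of $E$ whenever $v:B_s\to[-P^3,P^3]$ is $\aa$-harmonic in $B_{s-1}$.
\end{itemize}
On $\Gamma$ we choose $\psi$, $E$ and an orthonormal basis of $E$ in an $\FF_s$-measurable way.

With probability $1-O(1/r)$ we have $U=\CC\cap B_r$ and $r_*(0)\leq r$. Then $\Gamma$ holds, by Proposition~\ref{P:reg}(v), and by (vi) on $B_{r'}$ with $\kappa'(k+1)\geq5$. In that case the projection $X$ of $\ell_\xi|_U$ onto $E$ is within $1/P$ of $\ell_\xi|_U$, and both $X$ and $\psi|_U$ have norm at most $P^4$.

Let $F$ be the restriction of $Y$ to $E$, evaluated with $U$ in place of $\CC\cap B_r$. It is $\FF_s$-measurable, bounded and Lipschitz. Multiply it by a cut-off that equals one on the ball of radius $3P^4$ and vanishes outside the ball of radius $4P^4$. Then convolve it at scale $1/P$ with a Schwartz function of integral one whose Fourier transform is supported in the unit ball. We call the result $F$ again. Its Fourier transform is bounded by $P^C$ and supported in $\{f\in E:|f|\leq P\}$. Moreover,
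\[
\expec{Y(\ell_\xi+q)-Y(\ell_\xi)}=\expec{\mathbf 1_\Gamma\big(F(X+\psi)-F(X)\big)}+O(\Lambda r^{-\alpha}+r^{-1}).
\]

\step2 Frequency decomposition.

Let $\tau=P^{-\kappa/4}$, and let $\chi$ be a Schwartz function on $\R$ with $\hat\chi=1$ on $[-1,1]$. The function $F_1(X)=\int F(X+y\psi)\,\tau\chi(\tau y)\,dy$ satisfies $|F_1(X+\psi)-F_1(X)|\lesssim\tau$.

The Fourier transform of $F-F_1$ is supported on those $f$ with $|f|\leq P$ and $|(f,\psi)|\geq\tau$. For such $f$, testing with $\pm\psi$ gives
\[
P\mu_f(s)\gtrsim\frac{P\tau}{\Lambda\eta P^{2\kappa'N}}\geq r^dP^{3\kappa/4-2\kappa'N}\gtrsim s^dP^{\kappa/2}.
\]
Also $(f,X)=(f,\ell_\xi)$. Write $F-F_1$ as a Fourier integral in the chosen basis, and apply Proposition~\ref{P:F} with $r'$ and $\kappa'$ to each frequency. The contribution of $F-F_1$ is then $O(P^{-1})$. Since $P\geq r$, the lemma follows.
\end{proof}

\subsection{Proof of Lemma~\ref{L:unif}}
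Write $Z_j(h)=Y_j(h+q_j)-Y_j(h)$. The set $\mathcal P$ has a net of mesh $\eta/M$, in the supremum norm on $W$, with at most $M^{A'}$ elements, where $A'=A'(A,d)$. Passing to the net costs $O(1/M)$. Fix an even integer $K\geq4A'$. It suffices to prove, for each fixed $q\in\mathcal P$, that
\[
\big\langle\big(\avg_jZ_j(\ell_\xi)\big)^K\big\rangle\lesssim M^{-K/2}.
\]
Indeed, the expected maximum over the net is then $\lesssim M^{A'/K-1/2}\leq M^{-1/4}$.

Expand the power. Only $O(M^{K/2})$ of the $M^K$ terms have no index that occurs exactly once. Every other term has the form $F=Z_j\prod_iZ_i$, where the $K-1$ indices $i$ differ from $j$. We show that $|\expec{F(\ell_\xi)}|\lesssim M^{-K}$.

\step1 A harmonic polynomial that acts on one box only.

We construct a harmonic polynomial $p$ of bounded degree such that
\begin{equation}\label{eq:interp}
|p-q_j|\lesssim M^{-2K}\eta\ \text{ on }\square_j,\qquad|p|\lesssim M^{-2K}\eta\ \text{ on the other boxes in }F,
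\end{equation}
and $|p|\leq M^C\eta$ within distance $CM^2r$ of $W$.

For a unit vector $\omega\perp e_1$, let $z=(e_1+\sqrt{-1}\,\omega)\cdot(x-x_j)$. Every polynomial in $z$ is harmonic. As $\omega$ varies, these polynomials span all harmonic polynomials (Whittaker's representation), and finitely many $\omega$ suffice for degree at most $A$. Since $q_j$ is harmonic, we may assume by linearity that $q_j=\operatorname{Re}\pi(z)$, where $\pi$ is a polynomial with $|\pi(z)|\lesssim M^A\eta(1+|z|/r)^A$.

Let $z_1,z_2,\ldots$ be the values of $z$ at the centers of the other boxes in $F$, ordered by increasing modulus. Then $Mr\leq|z_\nu|\leq M^2r$. Put
\[
\chi(z)=\prod_\nu\big(1-(z/z_\nu)^N\big)^{N_\nu},\qquad N=2K+A,\qquad N_\nu=2K+3A+N\sum_{\nu'<\nu}N_{\nu'}.
\]
On $\square_j$ we have $\chi=1+O(M^{-N})$. On the box belonging to $z_\nu$, the $\nu$th factor is $O(M^{-N_\nu})$, each later factor is $O(1)$, and an earlier factor is $O(M^{NN_{\nu'}})$. There we also have $|\pi|\lesssim M^{3A}\eta$. So $p=\operatorname{Re}(\pi\chi)$ has the required properties.

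\step2 Telescoping.

Let $0\leq l<M^K$ be an integer. We apply Lemma~\ref{L:shift} to the observable $F/(2K)$ and the polynomial $lp$, on a cube of radius $M^2r$ and with $\Lambda=M^C$. If $C_1$ is large, its hypothesis holds and it gives
\[
\expec{F(\ell_\xi)}=\expec{F(\ell_\xi+lp)}+O(M^{-K}).
\]
By \eqref{eq:interp}, $F(\ell_\xi+lp)=Z_j(\ell_\xi+lq_j)\prod_iZ_i(\ell_\xi)+O(M^{-K})$. We average over $l$. Since
\[
\avg_lZ_j(\ell_\xi+lq_j)=M^{-K}\big(Y_j(\ell_\xi+M^Kq_j)-Y_j(\ell_\xi)\big),
\]
we obtain $|\expec{F(\ell_\xi)}|\lesssim M^{-K}$. \qed

\subsection{Proof of Proposition~\ref{P:T} -- induction over scales}
Let $\beta=\alpha_1/8\leq1/32$, and fix an integer $m\geq4(d+1)/\beta$. Define
\[
M_k=2^kM,\qquad r_{k+1}=M_k^4r_k,\qquad\eta_0=M^7r_0^2,\qquad\eta_{k+1}=M_k^{4m}\eta_k.
\]
Thus $\eta_k=\eta_0(r_k/r_0)^m$ and $\eta_k\geq M_k^7r_k^2$. For any given $C$, we have $r_k\geq M_k^C$ for all $k$ once $C_2$ is large.

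For a box $\square$ of the $r_k$-grid, let $S(\square,u)$ be the average score of $u$ over the boxes of the $r_0$-grid in $\square$. Set
\[
Y(\square,h,\eta):=\sup\{S(\square,u):u\in\mathcal R(\square),\ \osc_\square(u-h)\leq\eta\},\qquad y_k(\xi):=\expec{Y(\square,\ell_\xi,\eta_k)}.
\]
The tolerance $\eta_k$ grows much faster than $r_k$. We show that this gains almost nothing.

\step1 The induction step.

We claim that
\begin{equation}\label{eq:rec}
y_{k+1}(\xi)\leq y_k(\xi)+CM_k^{-1/4}\qquad\text{if }\eta_kr_k^{d+1}\leq|\xi|^{1-\beta/2}.
\end{equation}
For a box $\square$ of the $r_k$-grid, let $\tilde Y(\square,h)$ be the mean of $Y(\square,h,\eta)$ over $\eta\in[\eta_k/2,\eta_k]$. Since $Y(\square,h',\eta)\leq Y(\square,h,\eta+\osc_\square(h-h'))$, this is an observable with resolution $\eta_k/2$. It lies between $Y(\square,h,\eta_k/2)$ and $Y(\square,h,\eta_k)$.

Divide a box $\square^+$ of the $r_{k+1}$-grid into boxes $W$ of side $M_k^2r_k$. All but a proportion $O(1/M_k)$ of them have distance at least $2M_k^3r_k$ from the complement of $\square^+$. Fix such a $W$. With probability $1-O(1/r_k)$ we have $r_*\leq r_k$ at a given vertex of $W$; assume this.

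Let $u\in\mathcal R(\square^+)$ satisfy $\osc_{\square^+}(u-\ell_\xi)\leq\eta_{k+1}$. On the cube of radius $M_k^3r_k$ around that vertex, $u-\ell_\xi$ differs from an $\aa$-harmonic function by $O(M_k^6r_k^2)$, by Proposition~\ref{P:reg}(ii). We apply (vi) and (v) with degree $A=4m+1$. This gives a harmonic polynomial $q$ with $|q|\lesssim M_k^{4m}\eta_k$ on $W$ and
\[
\osc_W(u-\ell_\xi-q)\leq CM_k^6r_k^2+C\big(M_k^{-A-1}+r_k^{-\alpha}\big)M_k^{4m}\eta_k\leq\eta_k/2.
\]
The boxes of the $r_k$-grid in $W$ can be partitioned into rows of $M_k$ boxes. On each row, with $\mathcal P$ as in Lemma~\ref{L:unif},
\[
\avg_jS(\square_j,u)\leq\sup_{q\in\mathcal P,\ \Delta q=0}\ \avg_j\tilde Y(\square_j,\ell_\xi+q).
\]
The right-hand side does not depend on $u$. By Lemma~\ref{L:unif} its expectation is at most $y_k(\xi)+CM_k^{-1/4}$. Averaging over the rows and over $W$ gives \eqref{eq:rec}.

\step2 Concentration at the last scale.

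Fix $\Lambda\in\N$. Let $R$ be a large power of two, and let $k$ be the largest index with $\eta_k\leq R^{1-\beta}$. As $R\to\infty$ we have $M_k=R^{o(1)}$, so
\[
R^{1-2\beta}\leq\eta_k\leq R^{1-\beta},\qquad R^{1/(2m)}\leq r_k\leq R^{1/m}.
\]
For $R/\Lambda\leq|\xi|\leq\Lambda R$, the condition in \eqref{eq:rec} holds at all levels up to $k$. Hence $y_k(\xi)\leq y_0(\xi)+CM^{-1/4}$.

Group the boxes of the $r_k$-grid into cubic \textit{blocks} of side $\sim R^{3/4}$. We claim that almost surely, for all large $R$, all $\xi\in\Z^d$ in the above range and all blocks in $B_{\Lambda R}$,
\begin{equation}\label{eq:top}
\avg_{\square\text{ in the block}}Y(\square,\ell_\xi,\eta_k/4)\leq y_0(\xi)+CM^{-1/4}.
\end{equation}
To see this we localize. Let $L=\lceil\sqrt R\,\rceil$, fix $x\in\square$, and let $U$ be the set of vertices of $B_L(x)$ connected to $\partial B_L(x)$. Let $\ell'$ be the $\aa$-harmonic extension to $U$ of the boundary values $y\mapsto\xi\cdot y$. Let $Y'(\square)$ be $Y(\square,\ell',\eta_k/2)$, evaluated with $U\cap\square$ in place of $\CC\cap\square$. It depends only on the bonds in $B_L(x)$.

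On an overwhelming event, $U\cap\square=\CC\cap\square$ and $r_*(x)\leq r_k$. Then \eqref{eq:sub}, the maximum principle and \eqref{eq:C1} give
\[
\osc_\square(\ell'-\ell_\xi)\lesssim r_kRL^{-\alpha_1}\leq R^{1-4\beta+1/m}=o(\eta_k).
\]
So $Y(\square,\ell_\xi,\eta_k/4)\leq Y'(\square)\leq Y(\square,\ell_\xi,\eta_k)$ on that event. The variables $Y'(\square)$ in a block split into families, each consisting of $\gtrsim R^{d/4}$ independent variables. By Hoeffding's inequality, their average is at most $y_k(\xi)+1/M$ on an overwhelming event. There are polynomially many slopes and blocks, so \eqref{eq:top} follows from the Borel--Cantelli lemma.

\step3 Conclusion.

We work on the almost sure event that, for every $\Lambda$ and all large $R$, \eqref{eq:top} holds and $r_*\leq R^{1/(2m)}$ on $B_{R^2}$. Let $u_n$ and $Q$ be as in the proposition, and choose the power of two $R$ with $R\leq R_n<2R$.

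Consider a block in $R_nQ$. Apply \eqref{eq:C1} to $u_n$ on a cube of radius $\e R_n$ around it, with $\e$ small and fixed, and round the slope to a point $\xi\in\Z^d$. Since $\nabla\bar u$ does not vanish on $Q$, Lemma~\ref{L:comp}(a) gives $\Lambda$ such that $R/\Lambda\leq|\xi|\leq\Lambda R$ for all these blocks and all large $n$. With constants that now depend on $\bar u$ and $Q$, the oscillation of $u_n-\ell_\xi$ on the $R^{3/4}$-neighborhood of the block is $\lesssim(R^{-1/4})^{3/2}R^2=R^{13/8}$.

We apply \eqref{eq:C1} once more, to $u_n-\ell_\xi$ between the radii $r_k$ and $R^{3/4}$. For each box $\square$ of the $r_k$-grid in the block, this gives
\[
\osc_\square(u_n-\ell_\xi)\lesssim r_kR^{7/8}=o(\eta_k).
\]
Hence $S(\square,u_n)\leq Y(\square,\ell_\xi,\eta_k/4)$, and \eqref{eq:top} bounds the average score on the block. The blocks cover all but a vanishing proportion of $R_nQ$, and $y_0(\xi)=\expec{Y_0(\ell_\xi)}$. \qed

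\subsection*{Appendix: The regularity estimates}
\noindent\textit{Sources for Proposition~\ref{P:reg}.} Item (i) is contained in \cite{AP,Barlow}. Barlow \cite{Barlow} proves the Poincar\'e inequality, the Harnack inequality and Gaussian heat kernel bounds on $\CC$. Items (v) and (vi) are \cite[Theorem~1.2]{AD}, where they are stated in normalized $\ell^2$ norms. All these results hold beyond a random radius with stretched exponential tails. By a union bound, we may assume that for $r\geq r_*(x)$ they apply on all cubes of radius at least $\sqrt r$ centered in $B_{2r}(x)$.

The heat kernel bounds show that the mean exit time from $B_r$ is $\lesssim r^2$, which is (ii). The Poincar\'e and Harnack inequalities give (iii), and allow us to replace $\ell^2$ norms of $\aa$-harmonic functions by supremum norms on smaller cubes. For (iv), start a random walk in $B_r$ and stop it at time $\theta r^2$ or on reaching $\partial B_{2r}$. For small $\theta$ the second alternative has probability at most $\e$, and the heat kernel at time $\theta r^2$ is $\lesssim(\theta r^2)^{-d/2}$. (If $r$ is bounded in terms of $\e$, then (iv) is trivial.)

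In (v), the oscillation of $\psi-q$ on cubes of radius $r^{1-\e}$ is $\lesssim r^{-\e}\|q\|_{B_r}$, by (vi) with $k=0$. Its mean on such a cube is $\lesssim r^{\e d/2-\alpha}\|q\|_{B_r}$, by the $\ell^2$ estimate. This gives the supremum bound with a smaller $\alpha$.

\begin{proof}[Proof of Lemma~\ref{L:reg}]
Let $E(r)=\min_\xi\osc_{B_r}(v-\ell_\xi)$. We compare $v$ with its $\aa$-harmonic extension to $B_{r-1}$, and use (ii) and (vi) with $k=1$. This gives
\[
E(\theta r)\leq C\theta^2E(r)+Cr^2\|\La v\|_{B_R}\qquad(r_*\leq\theta r\leq r\leq R).
\]
Iteration with a small fixed $\theta$ bounds $(R/r)^{3/2}E(r)$ by the right-hand side of \eqref{eq:C1}. The optimal slopes at the radii $r$ and $\theta r$ differ by $\lesssim E(r)/r$, which is geometrically summable. So \eqref{eq:C1} holds with the optimal slope at the smallest radius.

For the second assertion, let $|\xi|=|\xi'|=1$, and divide $B_R$, up to a boundary layer, into boxes of side $l\sim\sqrt R$. On each box, replace $\ell_\xi$ by the $\aa$-harmonic extension of $\xi\cdot x$ from the boundary of the tripled box, set to zero on clusters that miss this boundary. Do the same for $\xi'$. By \eqref{eq:sub} and Caccioppoli's inequality, this changes the mean of $\aa\nabla\ell_\xi\nabla\ell_{\xi'}$ on the box by $O(l^{-\alpha_1})$ on an overwhelming event. The same bound holds in expectation, since $\aa\nabla\ell_\xi$ has all moments. The new means are bounded and have range of dependence $O(l)$. Hoeffding's inequality and a union bound over $R$ finish the proof.
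\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:comp}]
Estimate \eqref{eq:C1} gives asymptotic equicontinuity, and hence a convergent subsequence. Passing to the limit in \eqref{eq:C1} with the help of \eqref{eq:sub} shows that $\bar v\in C^{1,1/2}_{\rm loc}(O)$ and proves (a).

On a cube of radius $\e t_n$, \eqref{eq:C1} and Caccioppoli's inequality show that the mean of $\aa_n|\nabla(v_n-\ell_{\xi_n})|^2$ is $O(\e t_n^2)$, locally uniformly in $O$. Together with (a) and the second assertion of Lemma~\ref{L:reg}, this gives (b) as $\e\to0$.

For (c), let $\chi\in C_c^\infty(O)$, and let $\ell=(\ell_{e_1},\ldots,\ell_{e_d})$ be normalized so that $\ell(x)-x=o(t_n)$ for $|x|\lesssim t_n$. Test $\Delta_{\aa_n}v_n$ with $\chi(\ell/t_n)$. On open bonds, the gradient of this function is $t_n^{-1}\sum_i(\partial_i\chi(x/t_n)+o(1))\nabla\ell_{e_i}$. By (b) with $w_n=t_n\ell_{e_i}$,
\[
t_n^{-d}\sum\chi(\ell/t_n)\,\Delta_{\aa_n}v_n\ \longrightarrow\ -\ah\int\nabla\chi\cdot\nabla\bar v.\qedhere
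\]
\end{proof}

\end{document}
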